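# The ground state energy of the quantum $p$-spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p\ge2$ we prove that the ground state energy of the quantum $p$-spin Hamiltonian, optimized over all entangled states, has a limit, and we identify it. The limit is the supremum, over solutions of a one-spin self-consistency equation, of a Parisi functional plus an explicit quantum correction. It is strictly larger than the product-state energy for every $p\ge2$.

## 1. Introduction

Let $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ be the Pauli matrices. An index $\alpha=(I,\mathbf a)$ consists of a set $I=\{i_1<\dots<i_p\}\subset[N]$ and $\mathbf a\in\{1,2,3\}^p$. For triples $X_i$ attached to the sites, put $X_\alpha=\prod_kX^{a_k}_{i_k}$. Write $\mathrm{Av}_\alpha=\binom Np^{-1}\sum_\alpha$. With independent standard Gaussians $g_\alpha$, let
$$H_N=c_N\sum_\alpha g_\alpha\sigma_\alpha,\qquad c_N^2=N\Big/\binom Np,\qquad E_N=\frac{\lambda_{\max}(H_N)}N .$$

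### Previous results

Anschuetz, Gamarnik and Kiani [1] proved that the best energy of a *product* state converges for even $p$. Bhattacharya [2] proved this for all $p\ge2$ and gave a Parisi formula for the limit $E_{\rm prod}(p)$.

For $E_N$ itself, upper and lower bounds are known [1, 3]. They separate $E_N$ from $E_{\rm prod}(p)$ for sufficiently large $p$. Al-Ghattas, Gamarnik and Kiani [4] showed that large classes of states, including outputs of circuits with $o(N^2/\log N)$ gates, cannot beat $E_{\rm prod}(p)$. To our knowledge, convergence of $E_N$ was not known for any $p\ge2$.

Limits are known for two related families. Transverse-field spin glasses [5, 6, 7] have a positive path integral. In the SYK model, solved by He [8], the quenched and annealed free energies agree. The present model has neither property.

### The result

Put $\xi(t)=t^p$ and $\xi_q(d)=\xi(q+d)-\xi(q)-\xi'(q)d$.

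**The Parisi term.** Let $B$ be Brownian motion in $\mathbb R^3$, and define
$$\Phi_L(\gamma,f)=\sup_{|u|\le1}\mathbb E\Big[f\Big(\int_0^L\!\sqrt{\xi''}\,dB+\int_0^L\!\xi''\gamma u\,dt\Big)-\frac12\int_0^L\!\xi''\gamma|u|^2dt\Big],$$
where $u$ is progressively measurable. For a probability measure $\mu$ with finite support $R\subset[0,1]$, put $q=\int r^2d\mu$ and
$$\mathcal P(\mu)=\inf_{\gamma,V}\Big\{\Phi_q(\gamma,V^*)-\int V\,d\mu-\frac12\int_0^qt\xi''(t)\gamma(t)\,dt\Big\}.\tag{1}$$
Here $\gamma\ge0$ is bounded and nondecreasing, $V:R\to\mathbb R$, and $V^*(x)=\max_{r\in R}(r|x|+V(r))$. By Lemma 1, $\mathcal P$ is Lipschitz for the Wasserstein distance $W_2$, so it extends to all probability measures on $[0,1]$. The formula of [2] is $E_{\rm prod}(p)=\mathcal P(\delta_1)$.

**The one-spin problem.** For $\beta>0$, let $\mathcal C_\beta$ be the set of mixtures, by finite positive measures on $\omega\ge0$, of
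$$k_\omega(\tau)=\frac{\cosh\omega(\tau-\beta/2)}{\cosh(\omega\beta/2)},\qquad0\le\tau\le\beta .$$
This set is closed under sums and products. For $K\in\mathcal C_\beta$, let $\phi$ be the centered Gaussian process in $\mathbb R^3$ with covariance $\delta_{ab}K(|\tau-\tau'|)$. For $x\in\mathbb R^3$ and a product $S$ of Pauli matrices carrying time labels, put
$$\langle S\rangle_{K,x}=\frac{\mathbb E\operatorname{tr}\mathsf T\big[S\,e^{\int_0^\beta(x+\phi(\tau))\cdot\sigma\,d\tau}\big]}{\mathbb E\operatorname{tr}\mathsf T\,e^{\int_0^\beta(x+\phi(\tau))\cdot\sigma\,d\tau}},$$
where $\mathsf T$ denotes time ordering. Let $m_K(x)=\langle\sigma(0)\rangle_{K,x}$ and $Q_{K,x}(\tau)=\langle\sigma(0)\cdot\sigma(\tau)\rangle_{K,x}$.

A **$\beta$-solution** consists of a probability measure $\rho$ on $\mathbb R^3$, a number $q\in[0,1]$, and $D\in\mathcal C_\beta$ such that, with $K=\xi'(q+D)-\xi'(q)$,
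$$q=\int|m_K(x)|^2\rho(dx),\qquad q+D(\tau)=\int Q_{K,x}(\tau)\,\rho(dx).\tag{2}$$
Let $\mu$ be the law of $|m_K(x)|$ under $\rho$. The *susceptibility* and the *value* of the solution are
$$\chi=\int_0^\beta D(\tau)\,d\tau,\qquad\mathrm{Val}=\mathcal P(\mu)+\int_0^\beta\xi_q(D(\tau))\,d\tau .$$

**Theorem.** *Let $p\ge2$.*

*(i) $E_N$ converges almost surely and in $L^1$ to*
$$E_*(p)=\lim_{\beta\to\infty}\mathcal E_\beta,\qquad\mathcal E_\beta=\sup\big\{\mathrm{Val}:\ \beta\text{-solutions with }\chi\le\beta^{1/10}\big\}.$$
*Moreover $|E_*(p)-\mathcal E_\beta|\le C_p\beta^{-1/10}$ for all large $\beta$.*

*(ii) $E_*(p)>E_{\rm prod}(p)$.*

By (ii) and [4], circuits with $o(N^2/\log N)$ gates miss the ground state energy for every $p\ge2$, not only for large $p$. The parameter $\beta$ is a regularization; we make no claim about the free energy at positive temperature.

### Method

Equations (2) are of Bray–Moore type [9], and $\mathrm{Val}$ is in the spirit of the quantum TAP theory of Biroli and Cugliandolo [10].

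The upper bound (Section 4) is a cavity argument. It uses stochastic localization [11] and weak auxiliary baths. He [8] also uses auxiliary modes to factorize time-ordered correlations.

For the lower bound (Sections 5 and 6) we treat the couplings as quantum oscillators. Each spin starts entangled with a private bath that solves (2), and a unitary evolution transfers these baths into the couplings. This gives a good state for a tilted disorder. A uniform concentration argument, in the spirit of [12], removes the tilt.

Throughout, $\operatorname{tr}$ is the normalized trace, $\varrho(A)$ is the expectation of $A$ in a state $\varrho$, and inner products are linear in the second argument.

## 2. Classical estimates

Let $\mathbb B$ be the unit ball of $\mathbb R^3$. Identify $m\in\mathbb B^N$ with the product state having these Bloch vectors. For any state put $\pi(\varrho)=(c_N\varrho(\sigma_\alpha))_\alpha$, and write $H(m)=g\cdot\pi(m)$.

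Since $|\pi|\le C\sqrt N$, both $\|H_N\|$ and $\lambda_{\max}(H_N)$ are $C\sqrt N$-Lipschitz in $g$. By Gaussian concentration it suffices to study $\mathbb EE_N$.

The vector $\pi(m)$ is a bounded multiple of a coordinate projection of $N^{-(p-1)/2}m^{\otimes p}$. On $\mathbb B^N$ its first two derivatives therefore have norms at most $C$ and $C/\sqrt N$. In particular $\Lambda(g)=\sup_m|\nabla H(m)|$ is $C$-Lipschitz in $g$. The Sudakov–Fernique and matrix Khintchine inequalities give
$$\mathbb E\Lambda^2\le CN,\qquad\mathbb E\|H_N\|^2\le CN^2.\tag{3}$$

Let $\mu_m$ be the empirical law of the $|m_i|$. Let $O(m)=\{m':\mu_{m'}=\mu_m\}$, the orbit of $m$ under permutations and one-site rotations.

**Lemma 1.** *$\mathcal P$ is $W_2$-Lipschitz, and*
$$\sup_m\Big|\frac1N\mathbb E\max_{O(m)}H-\mathcal P(\mu_m)\Big|\to0,\qquad\mathbb E\sup_m\Big(\frac{H(m)}N-\mathcal P(\mu_m)\Big)_+\to0 .$$

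*Proof.* By (3), $P_N(\mu_m)=N^{-1}\mathbb E\max_{O(m)}H$ is $W_2$-Lipschitz uniformly in $N$. It suffices to prove $P_N(\mu_N)\to\mathcal P(\mu)$ when $\mu_N\to\mu$ and $\mu$ has finite support $R$. The assertions then follow from a finite $W_2$-net, (3), and concentration. The case $R=\{0\}$ is trivial.

Let $\nu$ be the law of a vector with uniform direction and length uniform on $R$. For $b\ge2$ put
$$F_b=\lim_{\delta\downarrow0}\lim_N\frac1{bN}\mathbb E\log\int_{W_2(\mu_m,\mu)<\delta}e^{bH(m)}\nu^{\otimes N}(dm),$$
where the inner limit may be taken as an upper or a lower limit. The covariance of $H$ is $N\xi(m\cdot m'/N)+O(1)$, and by Gaussian interpolation the $O(1)$ does not affect $F_b$.

Since $A\mapsto(\operatorname{Tr}A)^p$ is convex on positive matrices, the vector Parisi formula of Chen and Mourrat [13] applies, as does its large deviation form [14, Theorem 1.4 and Proposition 2.1]. These results say that $F_b-\frac b2\xi(q)=\inf_V(F(V)-\int V\,d\mu)$, where $F(V)$ is the self-overlap-corrected Parisi infimum for the prior $e^{bV(|m|)}\nu$. Only the trace of the matrix path enters. Let $\gamma/b$ be its distribution function, supported in $[0,L]$. In the control representation [15], and after absorbing a multiple of $r^2$ into $V$, the statement is
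$$F_b=\inf_{L\ge1,\ \gamma\le b,\ V}\Big\{\Phi_L(\gamma,V_b^*)-\int V\,d\mu-\frac12\int_0^Lt\xi''\gamma+\frac b2\int_q^L(t-q)\xi''\Big\},\tag{4}$$
where $V_b^*(x)=b^{-1}\log\int e^{b(x\cdot m+V(|m|))}\nu(dm)$.

We reduce (4) to (1) in three steps.

*Reduction to $L\le1$.* If $\gamma=b$ on $[L',L]$, the Cole–Hopf formula shows that the braces are unchanged on replacing $L$ by $L'$ and $V$ by $V+\frac b2(\xi'(L)-\xi'(L'))r^2$. So $L=q$ is also allowed in (4). Since $|u|-|u|^2/2\le1/2$, raising $\gamma$ to $\gamma'$ raises $\Phi_L$ by at most $\frac12\int\xi''(\gamma'-\gamma)$. Hence raising $\gamma$ to $b$ on $[1,L]$ does not increase the braces, and $L=1$ suffices.

*Replacing $V_b^*$.* We have $0\le V^*-V_b^*\le C_Rb^{-1}\log(2+b|x|)$, uniformly in $V$. For $L\le1$ the argument of $V_b^*$ has mean length $O(b)$. So we may replace $V_b^*$ by $V^*$ at cost $O(b^{-1}\log b)$.

*Reduction to $L=q$.* Take $L=1$ and put $\tilde V=V+\frac{r^2}2\int_q^1\xi''\gamma$. On $[q,1]$ use the constant control $u$, with $|u|\in R$, that maximizes $u\cdot X_q+\tilde V(|u|)$, where $X_q$ is the position at time $q$. This gives $\Phi_1(\gamma,V^*)\ge\Phi_q(\gamma,\tilde V^*)$. The braces in (4) then exceed those in (1), evaluated at $\tilde V$, by at least $\frac12\int_q^1(t-q)\xi''(b-\gamma)\ge0$.

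Thus $F_b\to\mathcal P(\mu)$ as $b\to\infty$. Finally, $\limsup_N|P_N(\mu_N)-F_b|\le C_Rb^{-1}\log b$. One direction follows from (3). For the other, restrict the integral to directions within $1/b$ of those of a maximizer. ∎

The next lemma lets us use trial states for a non-Gaussian disorder.

**Lemma 2.** *Let $(g,m,\varrho)$ be random, with expectation $\mathbf E$. Suppose that the law of $(g,m)$ has relative entropy at most $\kappa^2N$ with respect to $\mathrm{Gaussian}\otimes\mathrm{law}(m)$, and that $\mathbf E|\pi(\varrho)-\pi(m)|^2\le\delta^2N$. Then $\mathbf E\Lambda^2\le C(1+\kappa)^2N$. Moreover, for $0<\varepsilon\le1/2$,*
$$\mathbb EE_N\ge\mathbf E\,\mathcal P(\mu_m)+\frac1N\mathbf E\big[\varrho(H_N)-H(m)\big]-C(1+\kappa)\Big(\frac\delta\varepsilon+\varepsilon\sqrt{\log\tfrac1\varepsilon}\Big)-o(1).$$

*Proof.* Define
$$S(g,m)=\sup\big\{g\cdot(\pi(\varrho')-\pi(m)):\ |\pi(\varrho')-\pi(m)|\le\varepsilon\sqrt N\big\}.$$
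This is $\varepsilon\sqrt N$-Lipschitz in $g$, and $0\le S\le2\|H_N\|$. Its Gaussian mean $s(m)$ is constant on $O(m)$, by symmetry of the disorder.

For every $m'$ we have $\lambda_{\max}\ge H(m')+S(g,m')$. Maximize over an $\varepsilon\sqrt N$-net of $O(m)$ with at most $(3/\varepsilon)^{3N}$ points. Gaussian concentration, (3) and Lemma 1 give, uniformly in $m$,
$$\mathbb EE_N\ge\mathcal P(\mu_m)+s(m)/N-C\varepsilon\sqrt{\log(1/\varepsilon)}-o(1).$$

Talagrand's transport inequality [16] couples $g$ with a standard Gaussian vector $g'$, independent of $m$, so that $\mathbf E|g-g'|^2\le2\kappa^2N$. This gives the bound on $\Lambda$, and also
$$\mathbf E\|H_N\|^2\le C(1+\kappa)^2N^2,\qquad\mathbf ES(g,m)\le\mathbf Es(m)+C\varepsilon\kappa N .$$
Mixing $\varrho$ with the product state $m$ shows that
$$\varrho(H_N)-H(m)\le S(g,m)+2\|H_N\|\,\frac{|\pi(\varrho)-\pi(m)|}{\varepsilon\sqrt N}.$$
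Cauchy–Schwarz finishes the proof. ∎

## 3. Imaginary-time correlations

Consider $n$ spins with a Hamiltonian $A$ and independent Gaussian fields $\phi_i$ whose kernel lies in $\mathcal C_\beta$. An *insertion* $B$ is a product of one-site Pauli matrices carrying time labels. Put
$$Z[B]=\mathbb E_\phi\operatorname{tr}\mathsf T\big[B\,e^{\int_0^\beta(A+\sum_i\phi_i(\tau)\cdot\sigma_i)d\tau}\big],\qquad Z=Z[1],\qquad\langle B\rangle=Z[B]/Z .$$

These quantities are limits of finite-dimensional Gibbs correlations. Indeed, $k_\omega$ is the thermal two-point function of $\sigma^1$ for a qubit with Hamiltonian $\omega\sigma^3/2$. The time-ordered moments of $M^{-1/2}$ times a sum of $M$ independent copies converge to Gaussian moments, and the $k$th is bounded by $(k-1)!!$. So the Dyson series converge by domination. General kernels are uniform limits of finite mixtures.

The following finite-dimensional facts therefore carry over.

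* **(F1)** $Z>0$ and $|\langle B\rangle|\le1$. Correlations are invariant under rotation of the time circle. Equal-time correlations define a state. Also $\langle\sigma_i^a(0)\sigma_i^a(\cdot)\rangle-\langle\sigma^a_i\rangle^2\in\mathcal C_\beta$.
* **(F2)** Add a term $tY$ to the exponent, where $Y$ is Hermitian and may be linear in the Gaussian fields. Then $\psi(t)=\log Z$ is convex. In particular, adding a term of mean zero does not decrease $Z$.
* **(F3)** If $t$ is replaced by a complex step function $t(\tau)$, then $|Z[B]|\le\exp\big(\beta^{-1}\int_0^\beta\psi(\operatorname{Re}t(\tau))\,d\tau\big)$.

The inequalities in (F1) and (F3) follow from Trotter's formula and Hölder's inequality for Schatten norms.

**Lemma 3.** *In the setting of (F2), put $\Delta(R)=\psi(R)+\psi(-R)-2\psi(0)$. For every real step function $u$ with $|u|\le1$, every insertion $B$, and every $R>0$,*
$$\Big|\int_0^\beta u(\tau)\big\langle(Y(\tau)-\langle Y\rangle)B\big\rangle\,d\tau\Big|\le e^{\Delta(R)}/R .$$

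*Proof.* Take $t(\tau)=zu(\tau)$. Multiply the resulting $Z[B]$ by $\exp(-\psi(0)-z\langle Y\rangle\int u)$. This gives an entire function of $z$, whose derivative at $0$ is the integral in the statement.

We have $\psi'(0)=\beta\langle Y\rangle$, and convexity gives $\psi(t)-\psi(0)-t\psi'(0)\le\Delta(R)$ for $|t|\le R$. By (F3) the entire function is bounded by $e^{\Delta(R)}$ on $|z|\le R$. Apply Cauchy's estimate. ∎

## 4. The upper bound

**Proposition 4.** *For all $\beta,\bar\chi>0$ there is a $\beta$-solution with $\chi\le\bar\chi$ and*
$$\mathrm{Val}\ge\limsup_N\mathbb EE_N-\frac2\beta-\frac{36}{\bar\chi}.$$

Constants in this section may depend on $\beta$ and $\bar\chi$.

### 4.1 The perturbed system

Put $s_*=12/(\beta\bar\chi)$ and $\epsilon=N^{-1/4}$. Let $(\omega_j)_{j\ge1}$ enumerate the positive rationals. Independently, choose $s$ uniformly in $[s_*-2\epsilon,s_*-\epsilon]$ and $\lambda_j$ uniformly in $[2^{-j}\epsilon,2^{1-j}\epsilon]$. Take
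$$\phi_i=\zeta_i+\sum_j\lambda_j\phi_{i,j},$$
where the summands are independent, $\zeta_i$ has the constant kernel $s_*-s$, and $\phi_{i,j}$ has kernel $k_{\omega_j}$.

For $N-2\le n\le N$, let $A$ consist of the terms of $H_N$ supported in $[n]$, plus $\sum_{i\le n}y_i\cdot\sigma_i$. This defines $Z_n(y)$ and $\langle\cdot\rangle_n$. Let $\bar Z_n$ be the mean of $Z_n(y)$ for $y\sim N(0,sI)$.

Under the law $\mathbb P_n$, the variables $(g,s,\lambda)$ have their original law, and $y$ has conditional density $Z_n(y)/\bar Z_n$ with respect to $N(0,sI)$. Define
$$m_i=\langle\sigma_i\rangle_n,\qquad\hat m(\tau)=\frac1n\sum_im_i\cdot\sigma_i(\tau),\qquad\hat Q(\tau,\tau')=\frac1n\sum_i\sigma_i(\tau)\cdot\sigma_i(\tau').$$
Put $q=|m|^2/n$, $Q(\tau)=\langle\hat Q(0,\tau)\rangle_n$ and $D=Q-q\in\mathcal C_\beta$. Define $K$ and $\chi$ from $q,D$ as in Section 1. All of these are random.

Write the terms involving spin $n$ as $h\cdot\sigma_n$. For insertions $S$ at site $n$ and $B$ at the other sites,
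$$\frac{Z_n}{Z_{n-1}}\langle SB\rangle_n=\sum_k\frac1{k!}\sum_{a_1,\dots,a_k}\int\operatorname{tr}\mathsf T\Big[S\prod_l\sigma^{a_l}(\tau_l)\Big]\Big\langle B\prod_lh^{a_l}(\tau_l)\Big\rangle_{n-1}d\tau_1\cdots d\tau_k.\tag{5}$$
The last bracket includes the average over $\phi_n$.

Let $\mathbb P'$ be $\mathbb P_{n-1}$ extended by an independent $y_n\sim N(0,sI)$. Under $\mathbb P'$ the Gaussian coefficients of $h$ are independent of the smaller system. By Wick's rule and (F1), the last bracket in (5) has $L^2(\mathbb P')$ norm at most $C^k\sqrt{k!}$. So (5) converges in $L^2(\mathbb P')$, uniformly in $N$.

By (F2), $Z_n\ge Z_{n-1}$. Hence
$$d\mathbb P_n/d\mathbb P'\le Z_n/Z_{n-1},\quad\text{which is bounded in }L^2(\mathbb P').\tag{6}$$

Moving an insertion at site $n$ from $\tau$ to $\tau'$ changes the integrand of (5) only if some $\tau_l$ lies between them. By (6) and symmetry, if $B$ avoids site $i$ and $S\in\{1,\sigma_i^a(\tau'')\}$, then
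$$\mathbb E_n\big|\langle(\sigma_i^a(\tau)-\sigma_i^a(\tau'))SB\rangle_n\big|\le C|\tau-\tau'|.\tag{7}$$

### 4.2 Factorization

**Lemma 5.** *Let $n\in\{N-1,N\}$. Uniformly over $\tau,\tau'$ and deterministic insertions $B$ of bounded length,*
$$\mathbb E_n\big|\langle(\hat Q(\tau,\tau')-Q(|\tau-\tau'|))B\rangle_n\big|\to0,\tag{8}$$
$$\mathbb E_n\frac1n\sum_{i,a}\big|\langle(\sigma_i^a(\tau)-m_i^a)B\rangle_n\big|\to0.\tag{9}$$

*Proof of (8).* Fix $j$ and apply Lemma 3 to the perturbation $\lambda_j\mapsto\lambda_j+t/(n\epsilon)$.

By Jensen's inequality, the conditional mean of $\Delta(R)$ over $y$ is at most the corresponding second difference of $\log\bar Z_n$. This function is convex in $\lambda_j$. By Gaussian integration by parts, its derivative has modulus at most $3\beta^2n|\lambda_j|$. Averaging the second difference over $\lambda_j$ therefore gives
$$\mathbb E_n\Delta(R)\le C_jR^2/(n\epsilon^2)\to0 .$$

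Let $F(\tau,\tau')$ be the correlation in (8). It is bounded and symmetric. Integrate by parts in $\phi_{i,j}$ in Lemma 3, and let $N\to\infty$ and then $R\to\infty$. We obtain, uniformly in $B$,
$$\mathbb E_n\Big|\iint u(\tau)k_{\omega_j}(|\tau-\tau'|)F(\tau,\tau')\,d\tau\,d\tau'\Big|\to0 .$$

The symmetrizations of these test functions span a dense subspace of the symmetric $L^2$ functions. To see this, note that by Stone–Weierstrass the $k_{\omega_j}$ span a dense set of even continuous functions on the time circle. A symmetric $f$ orthogonal to all the test functions therefore satisfies $f(\tau,\tau+d)=-f(\tau-d,\tau)$ almost everywhere. For irrational $d/\beta$, Fourier expansion in $\tau$ forces $f(\cdot,\cdot+d)=0$.

Thus $\mathbb E_n|\iint\varphi F|\to0$ for every $\varphi\in L^2$. By (7), $F$ is Lipschitz in $L^1(\mathbb P_n)$, up to an error $O(1/n)$ from the sites of $B$. Taking indicators of small squares for $\varphi$ proves (8).

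*Proof of (9).* Fix $g$ and $\lambda$. As a function of $(s,y)$, $Z=Z_n$ solves the backward heat equation. Hence
$$\Big(\partial_s+\frac12\Delta_y\Big)\frac{|\nabla Z|^2}Z=Z\,\|\nabla^2\log Z\|_{HS}^2 .$$
Integrate against $N(0,sI)$ and then over $s$. Since $|\nabla\log Z|^2\le\beta^2n$, we get $\mathbb E_n\|\nabla^2\log Z\|_{HS}^2\le\beta^2n/\epsilon$.

Now perturb $y\mapsto y+te/n$ with $e\in[-1,1]^{3n}$. The last bound gives $\sup_e\psi''(0)\to0$ in probability. Also $|\psi'|\le C$.

Shifting the Gaussian variable $\zeta$ shows that
$$\psi(t)-\psi(0)+\frac{t^2|e|^2}{2n^2(s_*-s)}$$
is the cumulant generating function of $e\cdot\zeta/(n(s_*-s))$ under the posterior law of $\zeta$. The added term is $o(1)$. This random variable thus has bounded exponential moments and vanishing variance. Hence $\sup_e\Delta(R)\to0$ in probability.

Apply Lemma 3, choosing the signs $e_i^a$ separately for real and imaginary parts. This proves (9) with $\sigma_i^a(\tau)$ averaged over any fixed interval. By (7), it proves (9). ∎

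Consequently, in any correlation of bounded degree we may replace $\hat Q$ by $Q$ and $\hat m$ by $q$, one factor at a time, with error $o(1)$ in $L^1$. The random coefficients $m_i^a$ are bounded and are handled by the triangle inequality.

### 4.3 Self-consistency

**Lemma 6.** *Under $\mathbb P_N$ there are random $x_1,\dots,x_N\in\mathbb R^3$ with $\mathbb E_N|x_i|\le C$ such that, in probability,*
$$\frac1N\sum_i|m_i-m_K(x_i)|\to0,\qquad\Big\|Q-\frac1N\sum_iQ_{K,x_i}\Big\|_{L^1[0,\beta]}\to0 .$$

*Proof.* By symmetry it suffices to treat the one- and two-point functions of site $N$. By (6) we may work under $\mathbb P'$. Primes refer to the system with $N-1$ spins. Put $x_N=y_N+\nabla_NH(m')$ and $\tilde h=h-x_N$. All moments of $x_N$ are bounded under $\mathbb P'$.

Consider $M=\langle\prod_{l\le k}\tilde h^{a_l}(\tau_l)\rangle_{N-1}$. Compute its first two moments over the couplings of site $N$ by Wick's rule. The field $\phi_N$ and coincidences of sites contribute $o(1)$. Since $c_N^2\binom{N-1}{p-1}=p$, a contraction inside $M$ inserts
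$$p\,\delta_{ab}\big[\hat Q'(\tau,\tau')^{p-1}-\hat m'(\tau)^{p-1}-\hat m'(\tau')^{p-1}+q'^{\,p-1}\big].$$
By Lemma 5 this may be replaced by $\delta_{ab}K'(|\tau-\tau'|)$.

A term with a contraction between $M$ and $\overline M$ is bounded by a constant times an average of $|\langle(\sigma_{\alpha'}(\tau)-m'_{\alpha'})B\rangle_{N-1}|$, where $\alpha'$ has $p-1$ sites. This tends to zero by telescoping and (9). So $M$ differs by $o(1)$ in $L^2$ from the corresponding moment of a Gaussian field with kernel $K'$.

Insert this in (5) with $B=1$. Term by term we obtain the series defining $\langle S\rangle_{K',x_N}$. The tails are uniformly small and both denominators are at least $1$. Hence $\langle S\rangle_N-\langle S\rangle_{K',x_N}\to0$ in probability.

It remains to replace $K'$ by $K$. Use (5) with $S=1$, and with $\hat Q'-Q'$ or $\sigma_i^a-m_i'^a$ in place of $B$. By Wick's rule and Lemma 5, the second moment of each term tends to zero, after averaging over $i$ in the second case. Thus $Q(\tau)-Q'(\tau)\to0$ and $q-q'\to0$, and so $\|K-K'\|_{L^1}\to0$.

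Finally, the Dyson series shows that $m_K(x)$ and $Q_{K,x}$ are uniformly continuous in $(K,x)\in L^1\times\mathbb R^3$ on sets where $K(0)$ and $x$ are bounded. ∎

### 4.4 The energy

Fix a smooth $\varphi:\mathbb R_+\to[0,1]$ equal to $1$ on $[0,\bar\chi/2]$ and to $0$ on $[\bar\chi,\infty)$.

The conditional density $f\propto Z_N(y)e^{-|y|^2/2s}$ of $y$ satisfies $\int f\Delta_y\log f=-\int f|\nabla\log f|^2\le0$. Also $\Delta_y\log Z_N=N\beta\chi$. Therefore
$$\mathbb E_N\chi\le\frac3{\beta s_*}+o(1)=\frac{\bar\chi}4+o(1),\qquad\mathbb E_N\varphi(\chi)\ge\frac12-o(1).\tag{10}$$

Let $\bar\psi(t)$ be $\log\bar Z_N$ with $H_N$ replaced by $tH_N$. By (F2), $\bar\psi(1)\ge\beta\lambda_{\max}-N\log2$. Wick's rule gives $\bar\psi(0)\le\frac32N\beta^2(s_*+o(1))$. Since $\bar\psi'(1)\ge\bar\psi(1)-\bar\psi(0)$,
$$\mathbb E_N\Big[E_N-\frac{\langle H_N\rangle}N\Big]\le\frac{\log2}\beta+\frac{18}{\bar\chi}+o(1).\tag{11}$$
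The integrand is nonnegative, so we may insert the factor $\varphi(\chi)$.

We next show that
$$\mathbb E_N\,\varphi(\chi)\Big[\frac{\langle H_N\rangle-H(m)}N-\int_0^\beta\xi_q(D)\Big]\to0.\tag{12}$$
Put $u_\alpha=\langle\sigma_\alpha\rangle-m_\alpha$, so that $\langle H_N\rangle-H(m)=c_N\sum g_\alpha u_\alpha$, and integrate by parts in $g_\alpha$. The derivatives of $\varphi(\chi)$ and of $\log(Z_N/\bar Z_N)$ are $O(c_N)$. They contribute $O(\mathbb E_N\mathrm{Av}_\alpha|u_\alpha|)$, which is $o(1)$ by (9).

The remaining term is the expectation of $\varphi(\chi)$ times
$$\mathrm{Av}_\alpha\frac{\partial_\alpha u_\alpha}{c_N}=\int_0^\beta\Big[\langle\hat Q(0,\tau)^p\rangle-\mathrm{Av}_\alpha\langle\sigma_\alpha\rangle^2-p\big\langle\hat m(\tau)^{p-1}(\hat Q(0,\tau)-\hat m(\tau))\big\rangle\Big]d\tau+o(1).$$
By Lemma 5 the integrand may be replaced by $Q^p-q^p-pq^{p-1}(Q-q)=\xi_q(D)$. This proves (12).

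*Proof of Proposition 4.* Let $W_N=\mathcal P(\mu_m)+\int_0^\beta\xi_q(D)$, which is uniformly bounded. By (10)–(12), Lemma 1, and concentration of $E_N$,
$$\mathbb E_N\,\varphi(\chi)\Big[W_N-\mathbb EE_N+\frac2\beta+\frac{36}{\bar\chi}\Big]\ge\frac{1-\log2}\beta-o(1).$$
So with probability bounded below, $\chi\le\bar\chi$ and the bracket is positive. For each large $N$, choose such a realization for which $N^{-1}\sum|x_i|$ is bounded and the errors in Lemma 6 tend to zero.

Pass to a subsequence realizing $\limsup\mathbb EE_N$. Along a further subsequence, $q$ converges, the empirical law of the $x_i$ converges to some $\rho$, and the mixing measure of $D$ converges on $[0,\infty]$. Discarding any atom at infinity gives an $L^1$ limit $D\in\mathcal C_\beta$.

By Lemma 6 and the continuity noted in its proof, the limit satisfies (2). Its susceptibility is at most $\bar\chi$ and its value is $\lim W_N$. ∎

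## 5. Mean-field dynamics with quantum couplings

Related limits for classical couplings appear in the analysis of the quantum approximate optimization algorithm [17, 18]. We prove the version needed here.

Let $\mathcal H$ be a separable Hilbert space and $\Omega\in\mathcal H$ a unit vector. A *signal* is a triple of bounded operators on $\mathcal H$. On Gaussian $L^2$ space let $\mathsf b_\alpha=\partial/\partial g_\alpha$, so that $g_\alpha=\mathsf b_\alpha+\mathsf b_\alpha^*$.

Let $X_r(t)$, $0\le t\le T$, be finitely many uniformly bounded signals, piecewise strongly continuous together with their adjoints. Start from $\Psi=\Omega^{\otimes N}\otimes1$ and evolve by
$$\dot{\mathsf U}=c_N\sum_{r,\alpha}\big(\mathsf b_\alpha^*X_{r,\alpha}(t)-\text{h.c.}\big)\mathsf U,\qquad\mathsf U(0)=1.\tag{13}$$

To describe the limit, let $\mathcal F(\mathfrak h)$ be a bosonic Fock space with annihilation operators $\mathsf a(\cdot)$ and number operator $\mathcal N$. Put $\mathcal K=\mathcal H\otimes\mathcal F(\mathfrak h)$ and $\mathcal V=\mathbb C^3\otimes\mathcal K$. Identify $\Omega$ with $\Omega\otimes\text{vacuum}$. Fix an isometry $J:\mathbb C^3\otimes\mathcal V^{\otimes(p-1)}\to\mathfrak h$, and put
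$$F^a(v)=\sqrt p\,J(e_a\otimes v^{\otimes(p-1)}).$$
The *mean-field equation* for unitaries $U(t)$ on $\mathcal K$ is
$$\dot U=\sum_{r,a}\big(X_r^a(t)\,\mathsf a^*(F^a(v_r(t)))-\text{h.c.}\big)U,\qquad v_r(t)=U(t)^*X_r(t)U(t)\Omega\in\mathcal V.\tag{14}$$

Both generators are linear in the boson operators, with bounded coefficients. Their Dyson series therefore converge on vectors with finitely many bosons. The resulting propagators are unitary, and are bounded in the graph norm of the square root of the number operator.

**Lemma 7.** *(a) Given a unitary $U(t_0)$ with $U(t_0)\Omega\in\operatorname{Dom}\mathcal N^{1/2}$, equation (14) has a unique solution for $t\ge t_0$.*

*(b) Suppose that other data of this kind satisfy $\Omega_d\to\Omega$ and $U_d(t_0)\to U(t_0)$ strongly. Then $U_d(t)\to U(t)$ strongly for $t\ge t_0$.*

*Proof.* Let $V,V'$ be the propagators from time $t_0$ for two prescribed bounded families $v_r,v_r'$. Duhamel's formula gives
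$$\|(V(t)-V'(t))\psi\|\le C\|(\mathcal N+1)^{1/2}\psi\|\int_{t_0}^t\max_r\|v_r-v_r'\|\,ds,$$
and the same bound holds for the adjoints. Signals commute with $\mathcal N$. Picard iteration on the $v_r$ proves (a).

For (b), the same bounds show that $e_d(t)=\max_r\|v_{r,d}(t)-v_r(t)\|$ satisfies $e_d(t)\le o_d(t)+C\int_{t_0}^te_d$. Here $o_d\to0$ pointwise and boundedly, and $C$ depends only on the limiting solution. Gronwall's inequality and the display finish the proof. ∎

For a signal $Y$, write $Y_\alpha[t]=\mathsf U(t)^*Y_\alpha\mathsf U(t)$ and $y(t)=U(t)^*YU(t)\Omega$. Put $\Theta(t)=\int_0^t\sum_rv_r(s)^{\otimes p}ds$.

**Lemma 8.** *Let $U$ solve (14) with $U(0)=1$. For signals $Y,Y'$, as $N\to\infty$,*
$$\mathrm{Av}_\alpha\big\langle Y_\alpha[s]\Psi,Y'_\alpha[t]\Psi\big\rangle\to\langle y(s),y'(t)\rangle^p.\tag{15}$$
*The analogous statement holds for one-site averages, with exponent $1$. In the state $\mathsf U(t)\Psi$,*
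$$\frac1N\Big\langle\sum_\alpha\mathsf b_\alpha^*\mathsf b_\alpha\Big\rangle\to\|\Theta(t)\|^2,\qquad\frac{c_N}N\Big\langle\sum_\alpha\mathsf b_\alpha^*Y_\alpha\Big\rangle\to\langle\Theta(t),y(t)^{\otimes p}\rangle.\tag{16}$$

*Proof.* The Heisenberg equation gives $\mathsf U(t)^*\mathsf b_\alpha\mathsf U(t)\Psi=c_N\int_0^t\sum_rX_r(s)_\alpha[s]\Psi\,ds$. So (16) follows from (15).

*Notation.* Consider the contour running from $0$ to $T$ and back. Its points are $z=(t,\pm)$, with $dz=\pm dt$, and $\succ$ denotes contour order. A *word* $w$ consists of two operators on $\mathcal H$ of norm at most $1$, each attached to a contour point.

Introduce commuting symbols $[w]$. Let $\mathcal L_n([w_1]\cdots[w_k])$ be obtained by inserting $w_i$ at site $i$ in $\langle\Psi,\mathsf U(T)^*\mathsf U(T)\Psi\rangle$, for the system restricted to $n$ sites. Extend $\mathcal L_n$ linearly. By unitarity, $|\mathcal L_n(M)|\le1$ for every monomial $M$. For a family $\mathcal S$ of polynomials put
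$$\|\mathcal S\|=\sup_{j,k}\ \limsup_N\ \sup_{P\in\mathcal S,\ \deg M\le k}|\mathcal L_{N-j}(PM)|.$$
Let $\ell(w)$ be the corresponding one-site correlation for $U$. It suffices to show that the family of all $[w]-\ell(w)$ has seminorm zero.

*Cavity expansion.* Let $\hat Q_{rr'}(z,z')$ be the sum over $a$ of the symbols with $X_r^{a*}$ at $z$ and $X_{r'}^a$ at $z'$, scalar factors being taken outside. Expand in the terms of (13) that involve the site carrying $w$, and apply Wick's rule to their oscillators. Coincidences among the other sites contribute $O(1/N)$. For $n=N-j$ we obtain
$$\mathcal L_n([w]M)=\mathcal L_{n-1}(\Gamma_wM)+O(1/N),$$
$$\Gamma_w=\sum_k\frac{(-p)^k}{k!}\sum_{\mathbf r,\mathbf r'}\int_{z_l\succ z_l'}\theta_w\prod_{l=1}^k\hat Q_{r_lr_l'}(z_l,z_l')^{p-1}\,dz_l\,dz_l' .$$
Here $\theta_w$ is the expectation in $\Omega$ of the contour-ordered product of $w$ with the vertices $X^{a_l*}_{r_l}(z_l)$ and $X^{a_l}_{r'_l}(z_l')$, summed over the $a_l$. In particular $|\theta_w|\le C^k$.

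We have $\langle F^a(v),F^b(v')\rangle=p\,\delta_{ab}\langle v,v'\rangle^{p-1}$. So the Dyson expansion of (14) says that $\ell(w)$ equals $\Gamma_w$ with every symbol replaced by its value under $\ell$.

*Causality.* In any finite set of contour points, moving the point of largest time to the other branch does not change the order.

For a word with two distinct times, let $w^\flat$ be obtained by moving its later point in this way. Let $\delta(t)$ be the seminorm of the family of $[w]-[w^\flat]$ whose later time is at least $t$.

In $\Gamma_w-\Gamma_{w^\flat}$, the terms in which every vertex precedes that later time cancel. In each remaining term, sum over the two branches of the latest vertex, whose time is some $u>t$. The sign of $dz$ changes and $\theta_w$ does not. This produces a factor $\hat Q-\hat Q^\flat$, of seminorm at most $C\delta(u)$. Summing the series and using Fatou's lemma gives $\delta(t)\le C\int_t^T\delta(u)\,du$. Since $\delta\le2$, it follows that $\delta=0$.

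*Identification.* Let $e(t)$ be the seminorm of the family of $[w]-\ell(w)$ with both times at most $t$. Since $\delta=0$, the terms of $\Gamma_w$ having a vertex later than $t$ contribute nothing. The same holds in the series for $\ell(w)$, because $\ell(w)=\ell(w^\flat)$.

Telescope the difference of the products in the remaining terms. This gives
$$e(t)\le C\int_0^t\!\!\int_0^te(\max(u,u'))\,du\,du'\le C'\int_0^te(u)\,du.$$
Hence $e=0$. ∎

## 6. The lower bound

**Proposition 9.** *For large $\beta$, every $\beta$-solution with $\chi\le\beta^{1/10}$ satisfies*
$$\liminf_N\mathbb EE_N\ge\mathrm{Val}-C_p\beta^{-1/10}.$$

Fix such a solution. Write $m=m_K(x)$, $\tilde\sigma=\sigma-m$ and $G=\xi_q(D)\in\mathcal C_\beta$. Every member of $\mathcal C_\beta$ is the Laplace transform of a finite positive measure on $\mathbb R$. It extends continuously to the strip $0\le\operatorname{Re}z\le\beta$, analytically inside.

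### 6.1 The solution as a vector

We use the standard Fock representation of a thermal field. Split $K=K_1+K_2$ with $K_1=\xi''(q)D$. Both parts lie in $\mathcal C_\beta$; write $K_j(z)=\int e^{-z\omega}\nu_j(d\omega)$.

Let $\mathfrak h$ be a separable Hilbert space containing $\bigoplus_{j=1,2}\mathbb C^3\otimes L^2(\nu_j)$ with infinite codimension. For $z\in\Sigma=\{0\le\operatorname{Re}z\le\beta/2\}$, let $f_j^a(z)=e_a\otimes e^{-z\omega}$ in the $j$th summand. On $M_2(\mathbb C)\otimes\mathcal F(\mathfrak h)$, with $\sigma$ acting by left multiplication, put
$$\phi_j^a(z)=\mathsf a^*(f_j^a(z))+\mathsf a(f_j^a(-\bar z)),\qquad x'=x+m\int_0^\beta K_1,$$
$$W(z)=x'\cdot\sigma+\tilde\sigma\cdot\phi_1(z)+\sigma\cdot\phi_2(z).$$

Suppose first that the $\nu_j$ have compact support, so that $W$ is entire. Solve $\Xi'(z)=\Xi(z)W(z)$, $\Xi(0)=1$, by the Dyson series on $\bigcap_c\operatorname{Dom}e^{c\mathcal N}$. Let $\Omega_x$ be the normalization of $\Xi(\beta/2)(1\otimes\text{vacuum})$, and let
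$$v_x(z)=\Xi(z)\,\sigma\,\Xi(z)^{-1}\Omega_x .$$
For real $t$, the operator $\Xi(it)^{-1}$ is the unitary propagator with generator $-iW(it)$.

For $z\in\Sigma$, the vector $v_x(z)$ is a Dyson series along the broken line $0\to z\to\beta/2$. After normal ordering it involves only values of $f_j$ and $K_j$ on $\Sigma$. Its $k$th term has norm at most $C^k/\sqrt{k!}$, locally uniformly in $z$. For general $\nu_j$ we may therefore define $\Omega_x$, $v_x$ and $\Xi(it)$ by restricting to $|\omega|\le R$ and letting $R\to\infty$.

For real $\tau\le\tau'$, the contraction of $\phi_j^a(\tau)\phi_j^b(\tau')$ is $\delta_{ab}K_j(\tau'-\tau)$, and $W(\tau)^*=W(-\tau)$. Inner products of our vectors at real arguments are thus one-spin correlations on the circle $[-\beta/2,\beta/2]$. The scalar factor $e^{-m\cdot\int\phi_1}$ shifts $\phi_1$ by $-m\int K_1$, which turns $x'$ into $x$. Hence, first for real arguments and then by analyticity on $\Sigma$,
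$$\langle\Omega_x,v_x^a(z)\rangle=m^a,\qquad\langle v_x(z),v_x(z')\rangle=Q_{K,x}(\bar z+z').$$

Let $\mathcal H_0=L^2(\rho;M_2(\mathbb C))$, and let $\Omega_*$ and $v(z)$ be the direct integrals over $x$. Put $v_0=m\Omega_*$ and $\tilde v=v-v_0$. By (2),
$$\|v_0\|^2=q,\qquad\langle v_0,\tilde v(z)\rangle=0,\qquad\langle\tilde v(z),\tilde v(z')\rangle=D(\bar z+z').\tag{17}$$

In a tensor power of $v_0+\tilde v$, let $[\cdot]_1$ denote the terms with exactly one factor $\tilde v$, and let $[\cdot]_2$ denote those with at least two. Put
$$\mathbf w(z)=[v(z)^{\otimes p}]_2=\tilde v\otimes[v^{\otimes(p-1)}]_1+v\otimes[v^{\otimes(p-1)}]_2 .$$
Then (17) gives
$$p\big\langle[v(z)^{\otimes(p-1)}]_j,[v(z')^{\otimes(p-1)}]_{j'}\big\rangle=\delta_{jj'}K_j(\bar z+z'),\qquad\langle\mathbf w(z),\mathbf w(z')\rangle=G(\bar z+z').\tag{18}$$

For a vector $\psi$ write $\mathsf a\psi=\sum_k\mathsf a(e_k)\psi\otimes e_k$, where $(e_k)$ is an orthonormal basis of $\mathfrak h$. Commuting $\mathsf a$ through the Dyson series gives
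$$\mathsf a\Omega_*=\int_0^{\beta/2}\sum_a\big(\tilde v^a(\tau)\otimes f_1^a(\tau)+v^a(\tau)\otimes f_2^a(\tau)\big)d\tau.\tag{19}$$
In particular $\Omega_*\in\operatorname{Dom}\mathcal N^{1/2}$.

### 6.2 Transferring the bath into the couplings

In Section 5 take $\mathcal H=\mathcal H_0\otimes\mathcal F(\mathfrak h)$. This Fock factor is a *private* bath, with annihilation operators $\mathsf c(\cdot)$. Then $\mathcal K=\mathcal H_0\otimes\mathcal F(\mathfrak h\oplus\mathfrak h)$. The objects of Section 6.1 use the second copy of $\mathfrak h$, with the private bath empty.

Let $\mathsf a\Omega_*=\sum_k\mathsf a(u_k)\Omega_*\otimes u_k$ be a Schmidt decomposition with nonzero terms. Let $P$ be the projection onto the closed span of the $u_k$. For a contraction $A$ on $\mathfrak h$, define the unitary
$$R(A)=\begin{pmatrix}(1-A^*A)^{1/2}&-A^*\\A&(1-AA^*)^{1/2}\end{pmatrix}.$$
Let $S=\Gamma(R(P))$, where $\Gamma$ denotes second quantization. All bosons of $\Omega=S^*\Omega_*$ are private, so $\Omega\in\mathcal H$.

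By (18) and the infinite codimension, we can choose the isometry $J$ so that
$$\sqrt p\,J\big(e_a\otimes(S^*)^{\otimes(p-1)}[v(z)^{\otimes(p-1)}]_j\big)=f_j^a(z),\qquad j=1,2.\tag{20}$$
Regroup $\mathcal V^{\otimes p}=\mathcal K\otimes(\mathbb C^3\otimes\mathcal V^{\otimes(p-1)})$ and put $\hat J=\sqrt p\,(1\otimes J)$. Thus $\hat Jv^{\otimes p}=\sum_av^a\otimes F^a(v)$. Equation (19) becomes
$$\mathsf c\,\Omega=\hat J\Theta,\qquad\Theta=(S^*)^{\otimes p}\int_0^{\beta/2}\mathbf w(\tau)\,d\tau.\tag{21}$$
The essential point is that $\Theta$ is a *symmetric* tensor. This allows $p$ private bosons at different sites to merge into one quantum of a coupling.

**Lemma 10.** *There are unit vectors $\Omega_d\to\Omega$ in $\mathcal H$ and signals on $[0,1]$, depending on $d$, whose mean-field solutions with $U_d(0)=1$ satisfy $U_d(1)\to S$ strongly and $\Theta_d(1)\to\Theta$.*

*Proof.* The vectors $\psi_k=\mathsf c(u_k)\Omega$ are orthogonal and nonzero. Let $\Pi_d$ project $\mathcal V$ onto $\mathbb C^3\otimes\operatorname{span}(\psi_k:k\le d)$. Let $P_d$ project $\mathfrak h$ onto $\operatorname{span}(u_k:k\le d)$.

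By (21), $\Pi_\infty$ acting on the first factor fixes $\Theta$. By symmetry this holds for every factor. Hence $\Pi_d^{\otimes p}\Theta\to\Theta$. Also, the projections $P_d'=J(1\otimes\Pi_d^{\otimes(p-1)})J^*$ increase to a projection that fixes every $u_k$.

A symmetric tensor over a finite-dimensional complex space is a finite sum of $p$th powers. So there are triples $\zeta_r$ of vectors in $P_d\mathfrak h$ with
$$(1-1/d)\,\Pi_d^{\otimes p}\Theta=\sum_rv_r^{\otimes p},\qquad v_r^a=\mathsf c(\zeta_r^a)\Omega .$$
Put $A=\sum_{r,a}|F^a(v_r)\rangle\langle\zeta_r^a|$. Then $\sum_k\psi_k\otimes Au_k=\hat J\sum_rv_r^{\otimes p}$. Comparing with (21) gives $A=(1-1/d)P_d'P_d$. In particular $\|A\|<1$, and both $A$ and $A^*$ converge strongly to $P$ as $d\to\infty$.

Let $\Omega_d$ be the normalized projection of $\Omega$ onto states with at most $n$ bosons. Redefine $v_r$ and $A$ using $\Omega_d$ in place of $\Omega$. Choose $n=n(d)\ge d$ so large that $A$ and $\sum v_r^{\otimes p}$ change by at most $1/(2d)$ in norm. Then still $\|A\|<1$.

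Put $Z_t=(1-t^2A^*A)^{1/2}$. Let $X_r^a(t)$ be $\mathsf c(Z_t^{-1}\zeta_r^a)$, cut off to states with at most $n$ private bosons. These signals are bounded.

Consider the first equation in (14) with the constant vectors $v_r$. The subspace with at most $n$ bosons in total is invariant. On it, the generator is the second quantization of
$$\begin{pmatrix}0&-Z_t^{-1}A^*\\AZ_t^{-1}&0\end{pmatrix}.$$
Differentiating $R(tA)$ shows that $U_d(t)=\Gamma(R(tA))$ on this subspace. Therefore
$$U_d(t)^*X_r^a(t)U_d(t)\Omega_d=\mathsf c(Z_tZ_t^{-1}\zeta_r^a)\Omega_d=v_r^a,$$
and the second equation in (14) holds as well.

Finally, $\Theta_d(1)=\sum_rv_r^{\otimes p}\to\Theta$, and $R(A)\to R(P)$ strongly. ∎

### 6.3 Evolution at fixed disorder

Choose real numbers $\kappa_0,\dots,\kappa_p$ with $\sum_r\kappa_rr^k=\mathbf 1_{k\ge2}$ for $0\le k\le p$. For $0\le t\le T$, continue the evolution of Lemma 10 with the signals
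$$X_r(1+t)=(-i\kappa_r)^{1/p}\,e^{itx'\cdot\sigma}(m+r\tilde\sigma)e^{-itx'\cdot\sigma},\qquad r=0,\dots,p.$$
At finite $N$, the vector $\Psi_t=e^{-it\sum x_i'\cdot\sigma_i}\,\mathsf U(1+t)\Psi$ then evolves under the Hamiltonian $\tilde H+\sum_ix'_i\cdot\sigma_i$, where
$$\tilde H=H_N-H(m)-\nabla H(m)\cdot(\sigma-m),\qquad m_i=m_K(x_i).$$
This Hamiltonian commutes with all $g_\alpha$ and all $x_i$.

By (20), $U(1+t)=e^{itx'\cdot\sigma}\,\Xi(it)^{-1}S$ solves (14) with the vector $\Omega$. Indeed, it gives $v_r=(-i\kappa_r)^{1/p}S^*(v_0+r\tilde v(it))$. Summing over $r$, the generator in (14) is then
$$-i\,e^{itx'\cdot\sigma}\big(\tilde\sigma\cdot\phi_1(it)+\sigma\cdot\phi_2(it)\big)e^{-itx'\cdot\sigma},$$
as required. By Lemmas 7 and 10, as $d\to\infty$,
$$U_d(1+t)\to U(1+t)\ \text{strongly},\qquad\Theta_d(1+t)\to(S^*)^{\otimes p}\int_{it}^{\beta/2}\mathbf w(z)\,dz.\tag{22}$$

*Proof of Proposition 9.* Measure $g$ and $x_1,\dots,x_N$ in $\Psi_t$. Their joint law does not depend on $t$. Let $\varrho$ be the conditional state of the $N$ spins, averaged over $t\in[0,T]$. We apply Lemma 2 to $(g,m,\varrho)$. All limits below are taken in the order $N\to\infty$, $d\to\infty$, $T\to\infty$, using Lemma 8 and (22). Constants depend only on $p$.

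*Magnetizations.* All signals commute with $x$. So the $x_i$ are independent, with the law determined by $\Omega_d$, which tends to $\rho$. Hence $\mathbf E\,\mathcal P(\mu_m)\to\mathcal P(\mu)$.

*Entropy.* Apply Gross's logarithmic Sobolev inequality [19], conditionally on the $x_i$, to the norm of $\Psi_0$ as a function of $g$. It bounds the relative entropy in Lemma 2 by $2\langle\sum\mathsf b_\alpha^*\mathsf b_\alpha\rangle$. By (16) and (18), the entropy per site is asymptotically at most
$$2\|\Theta\|^2=4\int_0^{\beta/2}\tau G(\tau)\,d\tau\le C\chi^2 .$$
Here we used $G\le CD^2$, and $\tau D(\tau)\le\chi$ on $[0,\beta/2]$, where $D$ decreases.

*Distance from the product state.* Conditional expectation contracts $L^2$ norms. By (15), $N^{-1}\mathbf E|\pi(\varrho)-\pi(m)|^2$ is asymptotically at most
$$\lim_{T\to\infty}\Big\|\frac1T\int_0^T\big(v(it)^{\otimes p}-v_0^{\otimes p}\big)dt\Big\|^2 .$$
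By (17), this is the mass at $\omega=0$ of the measure representing $\xi(q+D)-\xi(q)$. That mass is at most $\beta^{-1}\int_0^\beta(\xi(q+D)-\xi(q))\le C\chi/\beta$.

In the same way, $N^{-1}\mathbf E\sum_i|\varrho(\sigma_i)-m_i|^2$ is asymptotically at most $\chi/\beta$.

*Energy.* By (16), (18) and (22), the expectation of $\tilde H/N$ in $\Psi_t$ tends to
$$2\operatorname{Re}\int_{it}^{\beta/2}\langle\mathbf w(it),\mathbf w(z)\rangle\,dz=2\operatorname{Re}\int_0^{\beta/2-it}G(z)\,dz=\int_0^\beta G(\tau)\,d\tau .$$
The last equality holds because $G(z)=G(\beta-z)$, so $G$ is real on $\operatorname{Re}z=\beta/2$.

The difference between $\varrho(H_N)-H(m)$ and $\varrho(\tilde H)$ is $\nabla H(m)\cdot(\varrho(\sigma)-m)$. By the bound on $\Lambda$ in Lemma 2, its mean per site is asymptotically at most $C(1+\chi)\sqrt{\chi/\beta}$ in absolute value.

Lemma 2 now gives
$$\liminf_N\mathbb EE_N\ge\mathrm{Val}-C(1+\chi)\Big(\frac{\sqrt{\chi/\beta}}\varepsilon+\varepsilon\sqrt{\log\tfrac1\varepsilon}\Big).$$
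Take $\varepsilon=\beta^{-9/40}$. The error is $O(\beta^{-1/8}\sqrt{\log\beta})$. ∎

## 7. Proof of the theorem

**(i)** Proposition 4 with $\bar\chi=\beta^{1/10}$ and Proposition 9 give, for all large $\beta$,
$$\mathcal E_\beta-C\beta^{-1/10}\le\liminf_N\mathbb EE_N\le\limsup_N\mathbb EE_N\le\mathcal E_\beta+C\beta^{-1/10}.$$
Hence both $\lim_N\mathbb EE_N$ and $\lim_\beta\mathcal E_\beta$ exist, and they agree with the stated rate. Gaussian concentration gives almost sure and $L^1$ convergence.

**(ii)** In Section 5 let $\mathcal H=\mathbb C^2\otimes\mathbb C^2$ carry two copies $\sigma_{(1)},\sigma_{(2)}$ of the spin. Let $\Omega$ be the state with $\sigma^3_{(1)}=\sigma^3_{(2)}=1$. Run the two constant signals $(-i)^{1/p}(\sigma^1_{(j)},0,0)$ for time $t$. The evolution commutes with $g$, which stays standard Gaussian. Given $g$, the two copies are independent and in the same state.

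The vectors $v_j$ in (14) are constant and orthonormal. So $U(t)=\exp(-it\sum_jh_j\sigma^1_{(j)})$, with $h_1,h_2$ independent $N(0,p)$ variables. Under $U(t)$ the two spins are uncorrelated, and each has mean $m=(0,0,r)$ with $r=e^{-2pt^2}$.

Put $\theta=\pi/(2p)$ and
$$Y=(\sigma^1\cos\theta-\sigma^2\sin\theta,\ \sigma^1\sin\theta+\sigma^2\cos\theta,\ \sigma^3).$$
Let $\varrho$ be the rotated conditional state of the first copy, so that $\varrho(\sigma_\alpha)$ is the conditional mean of $Y_\alpha$.

Apply (15) to $Y_{(1)}$, $Y_{(2)}$ and the constant signal $m$. Conditional independence gives $\mathbf E\,\mathrm{Av}_\alpha(\varrho(\sigma_\alpha)-m_\alpha)^2\to0$. By (16),
$$\frac1N\mathbf E\varrho(H_N)\to2\operatorname{Re}\big[it(\cos\theta-ir\sin\theta)^p\big]=2t+O(t^3).$$
Also $\mathbf EH(m)=0$. By Lemma 1 and homogeneity, $\mathcal P(\delta_r)=r^pE_{\rm prod}(p)$.

Apply Lemma 2 with $\kappa=0$, and let $N\to\infty$ and then $\varepsilon\to0$. This yields
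$$E_*(p)\ge e^{-2p^2t^2}E_{\rm prod}(p)+2t+O(t^3).$$
For small $t>0$ the right side exceeds $E_{\rm prod}(p)$. ∎
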